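\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{realization}{Realization Theorem}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\SO}{\mathrm{SO}(3)}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\Reg}{\mathcal{R}\mathrm{eg}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}

\title[Density of braids and the volume form of knots]{Density of braid groups in Hamiltonian groups and the volume form on the $\SU$--representation space of knot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that three punctures of a surface carry the same small holonomy. We prove that the braids on these punctures approximate every compactly supported Hamiltonian diffeomorphism, with vanishing Calabi invariant, of the space of dense $\SO$--representations of the surface (see Section~\ref{Proof}). In particular, for small holonomy the pure braid group of a sphere is dense in the Hamiltonian group of its $\SU$--representation space, whenever this space contains no abelian representation. We next show that every closed $1$--manifold with a volume form is a limit of small-angle representation spaces of hyperbolic knots, endowed with Dubois' volume form (see Section~\ref{Applications}).
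\end{abstract}

\maketitle

\section*{Motivation and main ideas}

In Casson's construction, and in its versions for knots due to Lin~\cite{Lin} and Heusener~\cite{Heu}, a representation space is the intersection of two standard submanifolds of the representation space of a surface. One of them is moved by a mapping class. Dubois~\cite{Dub} used this description to endow the $1$--manifold $\Reg(K)$ of regular $\SU$--representations of a knot group with a canonical volume form $\omega^K$, which is also a Reidemeister torsion~\cite{Dub2}. Which pairs $(\Reg(K),\omega^K)$ occur? Behind this lies a more basic question: \emph{which symplectic transformations of the representation space of a surface are close to mapping classes?}

Individual orbits are well understood. Goldman~\cite{Gol97} proved that the mapping class group acts ergodically, and orbit closures were studied by Previte--Xia~\cite{PX} and Golsefidy--Tamam~\cite{GT}. Less is known about the closure of the group itself. For the four-punctured sphere, Cantat--Loray~\cite{CL} showed that there is in general no invariant foliation or affine structure, and Rebelo--Roeder~\cite{RR} found open sets on which the action is not discrete. In the opposite direction, for an odd number of traceless punctures and dimension greater than $2$, Daemi--Scaduto~\cite{DS} proved that no non-trivial mapping class is even symplectically isotopic to the identity. Extending work of Zentner~\cite{Zen} and using ideas of Berger--Turaev~\cite{BT}, they also approximated every Hamiltonian diffeomorphism by holonomy perturbations. Such perturbations depend on continuous parameters and modify the flatness equation. We show that for small holonomy the braids alone suffice.

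Let $\Sigma$ be a compact connected oriented surface. Assign a conjugacy class of $\SO$ to each boundary component, and let $\cM$ be the space of conjugacy classes of representations $\pi_1(\Sigma)\to\SO$ with these boundary values. Assume that three distinguished components are assigned the rotations of angle $2\theta$, ie the class of the matrices of trace $2\cos\theta$ in $\SU$. The genus and the other classes are arbitrary. The representations with dense image form a symplectic manifold $\cM^\circ\subset\cM$. Let $\Gamma$ be the group of mapping classes which preserve each boundary component and become trivial when the three distinguished ones are capped with discs. Its elements are pure braids on three strands.

\begin{maintheorem}
There is a universal constant $\theta_0>0$ such that the following holds for $0<\theta\leqslant\theta_0$. Let $H_t$ be a compactly supported Hamiltonian on $\cM^\circ$ whose integral over each component vanishes for each $t$. Then its time-one map, extended by the identity, is a limit of elements of $\Gamma$. The convergence is uniform on $\cM$ and $C^\infty$ on compact subsets of $\cM^\circ$.
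\end{maintheorem}

The angle $\theta$ is fixed here; it does not tend to $0$ as the approximation improves. For a sphere we obtain a finitely generated dense subgroup of the Hamiltonian group (Corollary~\ref{sphere}). This is a classical counterpart of the density theorem of Freedman--Larsen--Wang~\cite{FLW} for the Jones representations.

The proof also allows $\theta$ to vary, and then answers the first question for small angles. Given a knot $K$ with meridian $m$, define the \emph{angle} $\theta\in[0,\pi]$ of a representation $\rho$ by $\Tr\rho(m)=2\cos\theta$. Let $\widehat R_0(K)$ be the space of \emph{all} conjugacy classes of irreducible $\SU$--representations of angle at most $\theta_0$.

\begin{realization}
Let $C$ be a non-empty closed $1$--manifold, $\vartheta\colon C\to(0,\theta_0)$ a smooth function and $\omega$ a volume form on $C$. There are hyperbolic two-bridge knots $K_j$ with $\widehat R_0(K_j)\subset\Reg(K_j)$, and diffeomorphisms $\psi_j\colon C\to\widehat R_0(K_j)$, such that
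\[
\theta\circ\psi_j\longrightarrow\vartheta\quad\text{and}\quad\psi_j^*\omega^{K_j}\longrightarrow\omega\qquad\text{in the $C^\infty$ topology.}
\]
\end{realization}

The starting point is that the generators of the pure braid group are close to the identity when $\theta$ is small. Their iterated commutators then converge to the identity, as in Ghys~\cite{Ghys} and in~\cite{RR}. In a compact simple Lie group, density would follow from Kuranishi's argument~\cite{Kur}. For diffeomorphisms, the commutators may oscillate faster and faster, and volume preservation excludes the contractions which Loray--Rebelo~\cite{LR} use to extract flows. We use instead a recursion inspired by the Solovay--Kitaev algorithm~\cite{DN}. A monomial of degree $n$ is essentially a bounded sum of Poisson brackets of monomials of degree about $n/2$. This lets us build, by induction on $n$, one braid for each monomial, with a controlled error. These braids serve as digits in which other Hamiltonians are expanded.

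\subsection*{Organization}
Section~\ref{Prelim} fixes the notation and recalls the Poisson geometry we need. Section~\ref{Algebra} studies the Poisson algebra of three strands. In Section~\ref{Construction} we construct the braids and prove density for three strands (Theorem~\ref{three}). Section~\ref{Proof} deduces the Main Theorem. Section~\ref{Applications} contains its first consequences and the proof of the Realization Theorem.

\section{Preliminaries}\label{Prelim}

\subsection{Some notation}
We view $\SU$ as the unit quaternions and $S^2$ as the pure ones. Set $C_\theta=\{\cos\theta+\sin\theta\,v\mid v\in S^2\}$ and call $v$ the \emph{axis}. We always assume $\theta\leqslant1/10$. For $\theta>0$ we identify $C_\theta$ with its image in $\SO$. A subgroup of $\SO$ containing an element of $C_\theta$ is either dense or preserves a line, so $\cM^\circ$ is open in $\cM$.

\subsection{Representation spaces of surfaces}\label{QP}
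Consider a surface with a base point on its boundary. Its space of representations in $\SU$ or $\SO$ carries a quasi-Poisson bivector, and so do the subspaces obtained by fixing the classes of other boundary components. The bivector assigns to a conjugation-invariant function $F$ a vector field $V_F$, which is linear in $dF$. We use the following facts, see~\cite{AKM,AMM,Gol86,LS}.
\begin{enumerate}
\item The formula $\{F,G\}=V_G(F)$ is a Poisson bracket on invariant functions, and $V_{\{F,G\}}=-[V_F,V_G]$. The flow of $V_F$ commutes with conjugation. It preserves the bivector, the holonomy of the based boundary component and the classes of the other components. On $\cM^\circ$ it induces the Hamiltonian flow of $F$ for Goldman's symplectic form.
\item Homeomorphisms fixing the based boundary component preserve the bivector.
\item If $F$ depends only on one summand of a boundary connected sum, then $V_F$ is the vector field of that summand, extended by zero.
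\item On $C_\theta^3$, the function $2-\Tr(A_1A_2)$ generates the flow $\dot A_i=\frac12[A_1A_2,A_i]$, $i=1,2$, $\dot A_3=0$. The same holds for $A_2A_3$ and for $A_1A_2A_3$. At a non-commuting triple, the map $(A_1,A_2,A_3)\mapsto A_1A_2A_3$ is a submersion, and the fields $V_F$ span the tangent space of its fibre.
\end{enumerate}

\subsection{Three strands}\label{Three}
Let $N=[0,1/10]\times(S^2)^3$. To a point $(\theta,v_1,v_2,v_3)$ we attach $A_i=c+sv_i$, where $c=\cos\theta$ and $s=\sin\theta$. The braid group acts smoothly on $N$, with $\sigma_1(A_1,A_2,A_3)=(A_1A_2A_1^{-1},A_1,A_3)$ and similarly for $\sigma_2$. Let $PB_3$ denote the pure braid group. Define
\begin{gather*}
X=2-\Tr(A_2A_3),\qquad Y=2-\Tr(A_1A_3),\qquad Z=2-\Tr(A_1A_2),\\
p=4-2c^2-c\,\Tr(A_1A_2A_3),\qquad W=X+Y+Z-p,\qquad q=XYZ-W^2,
\end{gather*}
and let $z=(p,X,Y,W)\colon N\to\IR^4$. Quaternion multiplication gives $X=s^2|v_2+v_3|^2$, the analogous formulas for $Y$ and $Z$, and
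\[
W=s^2(X+Y+Z)-4s^4-2cs^3\det(v_1,v_2,v_3).
\]
So for fixed $\theta>0$, the map $z$ determines the Gram matrix and the determinant of the axes, and conversely. Since $X+Y+Z\geqslant3s^2$, we also get
\begin{equation}\label{size}
2s^2\leqslant p\leqslant13s^2,\qquad 0\leqslant X,Y\leqslant2p,\qquad|W|\leqslant2p^{3/2}.
\end{equation}
By the Fricke relation, $q$ depends only on $\theta$ and $\Tr(A_1A_2A_3)$. Fact (4) and the trace identities give
\[
\{X,Y\}=W-\tfrac12XY,\qquad\{Y,Z\}=W-\tfrac12YZ,\qquad\{Z,X\}=W-\tfrac12ZX,
\]
while $p$ and $q$ are central. We regard this as a Poisson bracket on $\IR^4$. In differential forms on $\IR^4$ we always treat $p$ as a constant. Then
\begin{equation}\label{delta}
\{F,G\}=\delta(F\,dG),\qquad\text{where}\quad\delta\alpha=-\frac12\,\frac{d\alpha\wedge dq}{dX\wedge dY\wedge dW}.
\end{equation}
For $F\in C^\infty(\IR^4)$ we write $V_F$ for $V_{F\circ z}$. By fact (4), the fields of the coordinate functions are smooth on all of $N$, including $\theta=0$. Hence so is $V_F$.

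The braid $\sigma_1^2$ conjugates $A_1$ and $A_2$ by $A_1A_2$. By fact (4), it is the time-one map of the analytic function
\begin{equation}\label{twist}
2\arccos^2(1-Z/2)=2Z+O(Z^2).
\end{equation}
The same holds for $\sigma_2^2$, with $X$ in place of $Z$.

\subsection{Two useful lemmas}
Let $\Gamma$ be a group of diffeomorphisms of a compact manifold, and $\overline\Gamma$ its $C^\infty$ closure. Let $\cL(\Gamma)$ be the set of vector fields whose flow lies in $\overline\Gamma$. (On $N$, all our maps and fields preserve $\theta$.)

\begin{lemma}\label{closure}
{\rm(1)} Let $\tau_m>0$ tend to $0$, and let $\xi^m_t\to\xi$ in $C^\infty$, uniformly in $t\in[0,1]$. If the time-one map of $\tau_m\xi^m_t$ lies in $\overline\Gamma$ for each $m$, then $\xi\in\cL(\Gamma)$.

{\rm(2)} The set $\cL(\Gamma)$ is a closed Lie algebra, invariant under the normalizer of $\overline\Gamma$. The flow of a piecewise continuous path in $\cL(\Gamma)$ lies in $\overline\Gamma$.
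\end{lemma}
\begin{proof}
Flows depend continuously on vector fields. In (1), the $\lfloor t/\tau_m\rfloor$--th power of the time-one map therefore tends to $\exp(t\xi)$. Applying (1) to $\exp(\tau\xi)\exp(\tau\eta)$ shows that the closed set $\cL(\Gamma)$ is a vector space. It is invariant under its own flows, so it is a Lie algebra. Finally, approximate a path by step functions.
\end{proof}

\begin{lemma}\label{symbol}
Let $D$ be a differential operator of order $r$ and $w$ a function. Define $\sigma_w$ by $D(e^{tw}F)=e^{tw}(t^r\sigma_wF+O(t^{r-1}))$ as $t\to\infty$. Then
\[
\sum_{j=0}^{2r+1}(-1)^j\binom{2r+1}{j}D(w^jF)\;dD(w^{2r+1-j}G)=\pm(2r+1)!\,FG\,\sigma_w^2\,dw.
\]
\end{lemma}
\begin{proof}
The form $D(e^{tw}F)\,dD(e^{-tw}G)$ is a polynomial in $t$ with top term $\pm t^{2r+1}FG\sigma_w^2\,dw$. Differentiate it $2r+1$ times at $t=0$.
\end{proof}

\section{The Poisson algebra of three strands}\label{Algebra}

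\subsection{Rescaling}\label{rescale}
Let $\mu,h$ be small positive numbers. We replace $X,Y,Z,W,q$ by $h^2X,h^2Y,h^2Z,h^3W,h^6q$, we put $p=\mu h^2P$, and we multiply the bracket by $h$. In the new variables,
\[
Z=\mu P-X-Y+hW,\qquad q=XYZ-W^2,
\]
and \eqref{delta} still holds. These formulas make sense for $h=0$; we mark that case with a subscript $0$.

Let $\cP=\IR[P,X,Y,W]$, graded by $\deg P=\deg X=\deg Y=2$ and $\deg W=3$. Let $\Omega$ be the free $\cP$--module on $dX,dY,dW$, of degrees $2,2,3$. A \emph{monomial form} is a monomial times one of these generators. The \emph{order} of a polynomial or power series is the least degree which occurs in it. We have $\delta=\delta_0+h\delta_1$, where $\delta_0$ lowers the degree by one and $\delta_1$ preserves it. For a series or a form $F=\sum c_ee$, expanded in monomials, set
\[
\|F\|_R=\sum|c_e|R^{\deg e}.
\]

\subsection{The limit algebra}
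In this subsection $h=0$, we omit the subscript, and $p$ stands for $\mu P=X+Y+Z$. The bracket is invariant under cyclic permutation of $X,Y,Z$, and
\[
\{X,Y\}=W,\qquad\{X,W\}=\tfrac12X(Z-Y).
\]
Write $\cP'=\{\cP,\cP\}=\delta\Omega$ and $\cP''=\{\cP',\cP'\}$. Let $\xi,\eta,\zeta$ be the operators $\{X,\cdot\}$, $\{Y,\cdot\}$, $\{Z,\cdot\}$, so that $\xi+\eta+\zeta=0$.

\begin{lemma}\label{generation}
The space $\cP'$ is spanned by the Lie words of length at least $2$ in $X$ and $Y$.
\end{lemma}
\begin{proof}
Let $\mathfrak f$ be this span. It is generated by $W$ under $\xi$ and $\eta$. Since $\{W,\cdot\}=[\xi,\eta]$, we have $\cP'=\xi\cP+\eta\cP$. Moreover $\cP=\mathcal E\oplus W\mathcal E$ with $\mathcal E=\IR[p,q,X,Y]$, and $\xi,\eta$ map $\mathcal E$ into $W\mathcal E$. It thus suffices to prove that
\[
S=\{f\in\mathcal E\mid fW\in\mathfrak f\}
\]
equals $\mathcal E$. If a central element lies in $S$, then multiplication by it preserves $\mathfrak f$, hence $S$.

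Using $W^2=XY(p-X-Y)-q$, one computes that $\xi^2(X^aY^bW)$ is $W$ times
\begin{equation}\label{rec}
-(b+1)^2X^{a+1}Y^b+b(b+\tfrac12)(p-X)X^{a+1}Y^{b-1}-b(b-1)qX^aY^{b-2}.
\end{equation}
Taking $b=0$ shows that $S$ contains all powers of $X$. By symmetry it contains the powers of $Y$ and $Z$, hence also $p$. Taking $b=1$ gives $X^aY\in S$ for all $a$, and so $XY^2\in S$ by exchanging $X$ and $Y$. Then $(a,b)=(0,2)$ gives $q\in S$. Therefore $S$ is an $\IR[p,q]$--module. By \eqref{rec} and induction, first on $b$ and then on $a$, it contains every $X^aY^b$.
\end{proof}

\begin{lemma}\label{perfect}
The spaces $\cP'$ and $\cP''$ agree in all sufficiently large degrees.
\end{lemma}
\begin{proof}
The operators $\xi,\eta,\zeta$ commute on $\cP'/\cP''$, and by Lemma~\ref{generation} this module is generated by $W$. We have $\xi^2W=-XW$ and $\xi^4W=X^2W$, and likewise for $\eta$ and $\zeta$. In particular $pW=-(\xi^2+\eta^2+\zeta^2)W$. Now $\cP''$ contains
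\[
-2\{W,XW\}=X(Z-Y)W=\big(p(Z-Y)-(Z^2-Y^2)\big)W,
\]
which equals $\xi^2(\zeta^2-\eta^2)W$ in the quotient. By symmetry, $\xi^2\eta^2=\eta^2\zeta^2=\zeta^2\xi^2$ on the quotient. Together with $\xi+\eta+\zeta=0$, these equations have only the zero solution over $\mathbb C$. So the graded space $\cP'/\cP''$ has finite dimension.
\end{proof}

The next lemma is classical in the theory of the Brieskorn lattice.

\begin{lemma}\label{kernel}
If $\alpha\in\Omega$ is homogeneous and $\delta\alpha=0$, then $\alpha=df+g\,dq$ with $f,g$ homogeneous.
\end{lemma}
\begin{proof}
The derivatives of $q$ in $X,Y,W$ form a regular sequence, since together with $P$ they vanish only at the origin of $\mathbb C^4$. Hence $d\alpha\wedge dq=0$ implies $d\alpha=\beta\wedge dq$, with $\beta$ of smaller degree. Then $d\beta\wedge dq=0$, so $\beta=df+g\,dq$ by induction. Thus $d\alpha=d(f\,dq)$, and the Poincar\'e lemma concludes.
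\end{proof}

The useful consequence is that such a form differs from an element of $\ker\delta$, for $h\neq0$, by $O(h)$ terms of higher degree: just use the deformed $q$ in $df+g\,dq$.

\subsection{Splitting monomials}

\begin{prop}\label{split}
There are $\mu\in(0,1/2]$, $h_1>0$ and integers $n_1,C_1$ with the following property. If $h\leqslant h_1$, every monomial form $e$ of degree $n\geqslant n_1$ can be written
\[
e=\sum_{j=1}^{C_1}c_j\;\delta e_j'\,d(\delta e_j'')+k+r,
\]
where
\begin{itemize}
\item $|c_j|\leqslant C_1$, and $e_j',e_j''$ are monomial forms whose degrees have sum $n+2$ and differ from $n/2$ by at most $C_1$;
\item $k,r\in\Omega$ have order at least $n$, $\delta k=0$, and $\|r\|_R\leqslant\frac14R^n$ for $2\leqslant R\leqslant4$.
\end{itemize}
\end{prop}
\begin{proof}
First let $\mu=h=0$, so that $q=-XY(X+Y)-W^2$. The cubes of the partial derivatives $q_X,q_Y,q_W$ generate an ideal which contains all monomials in $X,Y,W$ of degree at least some $n_2$. Let $u,w$ range over $\{X,Y,W\}$. If $i\neq w$, then $q_i^2\,dw$ is a constant multiple of a form $\{w,u\}^2dw$. Moreover $q_w^3\,dw=q_w^2\,dq-\sum_{i\neq w}q_iq_w^2\,di$. So every monomial form $e_0$ in $X,Y,W$, whose coefficient has degree in $[n_2,n_2+2]$, has a homogeneous expression
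\begin{equation}\label{ezero}
e_0=\sum_{u,w}f_{uw}\{w,u\}^2dw+g\,dq .
\end{equation}
There are finitely many such $e_0$. For $\mu,h>0$, equation \eqref{ezero} holds up to an error of order at least $\deg e_0$, with coefficients $O(\mu+h)$. Fix $\mu$ so that this error has norm at most $\frac14R^{\deg e_0}$ whenever $h\leqslant\mu$.

\emph{Case 1: the coefficient of $e$ has degree at least $n_2$ in $X,Y,W$.} Then $e=m\,e_0$ for a monomial $m$ and some $e_0$ as above. Multiply \eqref{ezero} by $m$. The error gives $r$, and $mg\,dq$ gives $k$. What remains is a bounded combination of forms $m'm''\{w,u\}^2dw$, where we may choose monomials $m',m''$ whose degrees differ by at most $3$. By Lemma~\ref{symbol} with $D=\{\cdot,u\}$, each of these is
\[
\pm\frac16\sum_{j=0}^3(-1)^j\binom3j\,\delta(w^jm'du)\;d\big(\delta(w^{3-j}m''du)\big),
\]
as required.

\emph{Case 2: otherwise.} Then $e=P^je_0$, where $e_0$ belongs to another finite list and $j$ is large. By Lemmas~\ref{perfect} and~\ref{kernel}, there is a fixed $j_0$ and a homogeneous identity
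\[
P^{j_0}e_0=\sum c\;\delta_0e'\,d(\delta_0e'')+df+g\,dq_0 .
\]
Removing the subscripts creates an error $O(h)$ of higher order, which is small enough for $h\leqslant h_1$. Multiply by $P^{j-j_0}$ and share this factor evenly between $e'$ and $e''$. This is possible because $d$ and $\delta$ are $\IR[P]$--linear.
\end{proof}

From now on $\mu$ is fixed.

\section{Construction of the braids}\label{Construction}

We use the rescaled variables and bracket until Section~\ref{flows}. Let $N_h=\{P<1\}\subset N$. This set is invariant under braids and under all the fields $V_F$. By \eqref{size}, the coordinates $P,X,Y,W$ are bounded by $1$ on $N_h$. All radii lie in $[3/2,4]$, so the norms $\|\cdot\|_R$ control all derivatives on $N_h$.

The norms are submultiplicative. If $F$ has order at least $n$ and $\partial$ is a partial derivative, then for $0<\Delta\leqslant1$
\begin{equation}\label{cauchy}
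\frac{\|\partial F\|_{R-\Delta}}{(R-\Delta)^n}\leqslant C\,(n+\Delta^{-1})\,\frac{\|F\|_R}{R^n},
\end{equation}
and $\|F\|_R/R^n$ is non-decreasing in $R$. The case $n=0$ is the usual Cauchy estimate. Constants denoted $C$ or $c$ do not depend on $h$.

\subsection{Hamiltonians of braids}
A \emph{braid Hamiltonian} is a piecewise continuous path $(H_t)_{t\in[0,1]}$ of smooth functions on $\IR^4$, with a common compact support, such that the time-one map of $V_{H_t}$ on $N$ is a pure braid. It is \emph{exact} if $H_t=\delta\gamma_t$ for a path of smooth forms $\gamma_t$. A path of power series \emph{represents} it if the two agree as functions on $N_h$. By \eqref{twist}, the braids $\sigma_2^2$ and $\sigma_1^2$ have Hamiltonians represented by series of order $2$ of the form
\begin{equation}\label{gens}
2hX+O(h^2)\quad\text{and}\quad2hZ_0+O(h^2)\qquad\text{in the norm }\|\cdot\|_4 .
\end{equation}

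A path $\alpha_t$ of forms with power series coefficients is \emph{admissible} if $\delta\alpha_t$ represents an exact braid Hamiltonian. The \emph{mean} of a path is $\bar\alpha=\int_0^1\alpha_t\,dt$, and its \emph{length} at radius $R$ is $\int_0^1\|\alpha_t\|_R\,dt$. Admissible paths can be concatenated, which adds means and lengths. They can be reversed, which changes the sign of the mean. So it makes sense to concatenate any integer number of copies of a path. Adding a form in $\ker\delta$ also preserves admissibility.

\begin{lemma}\label{average}
{\rm(1)} Let $\alpha_t$ be admissible, of order at least $n\geqslant4$, and of length $\ell\leqslant c\Delta^3$ at radius $R$. There is an admissible path $\beta_t$ of order at least $n$ with
\[
\|\beta_t-\bar\alpha\|_{R-\Delta}\leqslant C\Delta^{-4}\ell^2\quad\text{for all }t.
\]

{\rm(2)} Let $H'_t,H''_t$ represent braid Hamiltonians. Suppose that their orders are at least $o',o''\geqslant2$, and that their lengths at radius $R$ satisfy $\ell'+\ell''\leqslant c\Delta^3$. There is an admissible path $\beta_t$ of order at least $o'+o''$ with
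\[
\|\beta_t-2t\,\bar H'd\bar H''\|_{R-\Delta}\leqslant C\Delta^{-4}\ell'\ell''(\ell'+\ell'')\quad\text{for all }t.
\]
\end{lemma}
\begin{proof}
Let $H_s$ be a braid Hamiltonian. Let $\phi^\tau_{s,u}$ be the flow of $\tau H$ from time $s$ to time $u$, on $\IR^4$ and on $N$. By variation of constants, the isotopy $\tau\mapsto\phi^\tau_{0,1}$ is generated by
\[
K_\tau=\int_0^1G_{s,1}\,ds,\qquad\text{where }G_{s,u}=H_s\circ(\phi^\tau_{s,u})^{-1}.
\]
So $K_\tau$ is a Hamiltonian of the same braid. Since $\partial_uG_{s,u}=\tau\{H_u,G_{s,u}\}$, the difference $K_\tau-\bar H$ is exact.

Now let $H_s$ be represented by a path of length $L$ at radius $R$, which we also call $H_s$. Iterating the last equation gives
\begin{gather*}
K_\tau=\bar H+\sum_{j\geqslant1}\tau^j\delta J_j,\\
J_j=\int_{s_0<\dots<s_j}H_{s_j}\,d\{H_{s_{j-1}},\{\dots,\{H_{s_1},H_{s_0}\}\}\}.
\end{gather*}
Use a loss of radius $\Delta/2$ for the derivatives of the $H_{s_i}$, and $\Delta/2j$ for each of the $j$ successive derivatives of the inner terms. This gives
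\[
\|J_j\|_{R-\Delta}\leqslant(Cj\Delta^{-2})^j\frac{L^{j+1}}{(j+1)!}\leqslant(C'\Delta^{-2})^jL^{j+1}.
\]
So the series converges for $L\leqslant c\Delta^2$. It represents $K_\tau$, by uniqueness for the transport equation on the invariant set $N_h$.

For (1), take $H_s=\delta\alpha_s$, which has length at most $C\ell/\Delta$ at radius $R-\Delta/2$, and put $\beta_\tau=\bar\alpha+\sum\tau^jJ_j$.

For (2), concatenate $H''$, $H'$, the reverse of $H''$ and the reverse of $H'$. Then $\bar H=0$ and $\delta J_1=2\{\bar H',\bar H''\}$, so we may replace $J_1$ by $2\bar H'd\bar H''$. All iterated integrals of a path followed by its reverse vanish. Hence the terms of $J_j$ which involve only $H'$, or only $H''$, cancel. The remaining terms have order at least $o'+o''$ and total norm at most $(C\Delta^{-2})^j\ell'\ell''(\ell'+\ell'')^{j-1}$. Sum over $j\geqslant2$.
\end{proof}

\subsection{One braid for each monomial}
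For $n\geqslant4$ put
\[
R_n=2+n^{-1/4},\qquad\varepsilon_n=\exp(-20n-\sqrt n).
\]
A \emph{digit} for a monomial form $e$ of degree $n$ is an admissible path $\alpha_t$ of order at least $n$ such that
\begin{equation}\label{digit}
\|\alpha_t-\varepsilon_ne\|_{R_n}\leqslant n^{-4}\varepsilon_nR_n^{\,n}\quad\text{for all }t.
\end{equation}
The same inequality then holds at every smaller radius.

\begin{prop}\label{digits}
There is $h_0>0$ such that, for $0<h\leqslant h_0$, every monomial form of degree at least $4$ has a digit.
\end{prop}

The proposition follows from the next two claims: take $n_0$ from the second, then $h_0\leqslant h_1$ from the first.

\begin{claim}
A given monomial form $e$ of degree $n\geqslant4$ has a digit for all sufficiently small $h$.
\end{claim}
\begin{proof}[Proof of the claim]
In this proof the constants may depend on $e$. By Lemma~\ref{generation}, $\delta_0e=\sum c_\lambda\lambda$, where the $\lambda$ are left-normed Lie words of length $n-2$ in $X$ and $Z_0$ for the limit bracket. Apply Lemma~\ref{average}(2) repeatedly, starting from \eqref{gens}. For each $\lambda$ we get an admissible path of order at least $n$. At radius $7/2$ it has length $O(h^{n-2})$ and mean $(2h)^{n-2}(\alpha_\lambda+O(h))$, where $\alpha_\lambda$ is homogeneous and $\delta_0\alpha_\lambda=\lambda$. By Lemma~\ref{kernel}, $e=\sum c_\lambda\alpha_\lambda+k+O(h)$, with $\delta k=0$ and $k$ of order at least $n$.

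Let $s=h^{1/2}$. Concatenate $\lfloor sc_\lambda(2h)^{2-n}\rfloor$ copies of each path, apply Lemma~\ref{average}(1), and add $sk$. The result is $se+O(s^2)$ at radius $3$, uniformly in $t$. The concatenation of $\lfloor\varepsilon_n/s\rfloor$ copies of it is $\varepsilon_ne+O(s)$, uniformly in $t$. This is a digit for small $h$.
\end{proof}

\begin{claim}
There is $n_0$ with the following property, for all $h\leqslant h_1$ and $n>n_0$. If all monomial forms with degree in $[4,n-1]$ have digits, then so do those of degree $n$.
\end{claim}
\begin{proof}[Proof of the claim]
All estimates are for large $n$. Put $\Delta=(R_{4n/5}-R_n)/3$, which is comparable to $n^{-1/4}$, and $\rho=R_n+\Delta$. Let $E$ be the set of monomial forms with degree in $[n,3n/2]$. It has $O(n^4)$ elements.

\emph{Commutators.} Split each $e\in E$, of degree $m$, by Proposition~\ref{split}, and write $k_e$ for its term $k$. The degrees $m',m''$ of $e_j',e_j''$ lie in $[n/3,4n/5]$. So these forms have digits, and \eqref{digit} holds for them at radius $R_n+3\Delta$. Apply $\delta$ to the two digits, and then Lemma~\ref{average}(2) with $R=R_n+2\Delta$. We obtain an admissible path $w_{e,j}$ of order at least $m$. Put $\eta_{e,j}=\varepsilon_{m'}\varepsilon_{m''}$. Since $m'+m''=m+2$ and $\sqrt{m'}+\sqrt{m''}\geqslant1.4\sqrt m$,
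\begin{equation}\label{fine}
\eta_{e,j}\leqslant\exp(-0.4\sqrt n)\,\varepsilon_m .
\end{equation}
Three derivatives occur in $\delta e'_j\,d(\delta e''_j)$, and each costs $O(n)$ by \eqref{cauchy}. The error term of Lemma~\ref{average}(2), divided by $\eta_{e,j}\rho^m$, is at most $\exp(Cn^{3/4})(3\exp(-20))^{n/3}$. Hence $w_{e,j}$ has length at most $Cn^3\eta_{e,j}\rho^m$ at radius $\rho$, and
\[
\big\|\bar w_{e,j}/\eta_{e,j}-\delta e_j'\,d(\delta e_j'')\big\|_\rho\leqslant Cn^{-1}\rho^m .
\]
Therefore
\begin{equation}\label{T}
k_e+\sum_jc_j\bar w_{e,j}/\eta_{e,j}=e+Te,
\end{equation}
where $Te$ has order at least $m$ and $\|Te\|_\rho\leqslant\frac12\rho^m$.

\emph{Correction.} Extend $T$ linearly to the span of $E$; its norm is at most $1/2$. Let $\pi$ be the truncation to degrees at most $3n/2$. Given $e_0$ of degree $n$, put
\[
x=\sum_{e\in E}x_ee=(1+\pi T)^{-1}e_0,\qquad\text{so that }\|x\|_\rho\leqslant2\rho^n .
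\]
Then $x+Tx-e_0=(1-\pi)Tx$ has order greater than $3n/2$, and norm at most $\rho^n$ at radius $\rho$. Consequently
\begin{equation}\label{tail}
\|x+Tx-e_0\|_{R_n}\leqslant R_n^{\,n}(R_n/\rho)^{n/2}\leqslant R_n^{\,n}\exp(-cn^{3/4}).
\end{equation}

\emph{Rounding.} For all $e$ and $j$, concatenate $\varepsilon_nx_ec_j/\eta_{e,j}$ copies of $w_{e,j}$, rounding this number towards $0$. The resulting path has order at least $n$ and length at most $Cn^3\varepsilon_n\rho^n$ at radius $\rho$. Apply Lemma~\ref{average}(1) to it, and add $\varepsilon_n\sum x_ek_e$. By \eqref{T}, we get an admissible path which differs from $\varepsilon_n(x+Tx)$ by two errors. We measure them at radius $R_n$, relative to $\varepsilon_nR_n^{\,n}$.

The rounding error is at most $\sum\|\bar w_{e,j}\|$. Since $\varepsilon_m\rho^m$ decreases with $m$, inequality \eqref{fine} bounds its relative size by $Cn^7\exp(-0.4\sqrt n)$. The error from Lemma~\ref{average}(1) has relative size at most $Cn^7(9\exp(-20))^n$. Together with \eqref{tail}, the total is less than $n^{-4}$ for large $n$. So the path is a digit for $e_0$.
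\end{proof}

\begin{corollary}\label{expand}
Let $h\leqslant h_0$. If $\beta\in\Omega$ has order at least $n\geqslant4$ and $\|\beta\|_2\leqslant c$, there is an admissible path with
\[
\|\beta_t-\beta\|_{3/2}\leqslant C\big(\|\beta\|_2^2+10^{-8n}\kappa^n\big)\quad\text{for all }t,
\]
where $\kappa=3\cdot10^8\exp(-20)<1$.
\end{corollary}
\begin{proof}
Write the mean of the digit of $e$ as $\varepsilon_{\deg e}(e+Te)$. Then $T$ extends to an operator of norm at most $1/2$ on the Banach space of forms of order at least $n$, with norm $\|\cdot\|_2$. So $\beta=\sum x_e(e+Te)$ with $\sum|x_e|2^{\deg e}\leqslant2\|\beta\|_2$. Keep finitely many terms, with negligible remainder. Concatenate $x_e/\varepsilon_{\deg e}$ copies of each digit, rounding towards $0$. The length is at most $4\|\beta\|_2$. The rounding error is at most $C\sum_{m\geqslant n}m^3\varepsilon_m2^m\leqslant C(3\exp(-20))^n$. Now apply Lemma~\ref{average}(1).
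\end{proof}

\subsection{Density for three strands}\label{flows}
Choose $\theta_0>0$ so that $p\leqslant a_0=\mu h_0^2/2$ whenever $\theta\leqslant\theta_0$. From now on $N$ denotes $[0,\theta_0]\times(S^2)^3$, and we return to the original variables.

\begin{theorem}\label{three}
Let $F,G\in C^\infty(\IR^4)$, with $F$ vanishing near the origin. Then the flow of $V_{\{F,G\}}$ lies in the closure of $PB_3$ in $\mathrm{Diff}(N)$.
\end{theorem}
\begin{proof}
Write $\cL=\cL(PB_3)$. Let $S(a)$ be the statement that $V_{\delta\gamma}\in\cL$ for every smooth form $\gamma$ vanishing on $\{p\leqslant a\}$. By \eqref{size}, it suffices to prove $S(a)$ for all $a>0$. The statement $S(a_0)$ is trivial. We show that $S(a)$ implies $S(a/2)$ for $a\leqslant a_0$.

Rescale with $\mu h^2=2a$, so that $h\leqslant h_0$ and $P=p/2a$. Let $\chi(P)$ be smooth, equal to $0$ for $P\leqslant1/8$ and to $1$ for $P\geqslant1/4$. Let $\psi(P)$ be smooth, equal to $1$ for $P\leqslant1/2$ and to $0$ for $P\geqslant3/4$. If $\gamma$ vanishes for $P\leqslant1/4$, then $\gamma=\psi\chi\gamma+(1-\psi)\gamma$, and $S(a)$ deals with the second term. Polynomial forms are dense and $\cL$ is a closed vector space. So it is enough to show that $V_{\psi\chi\delta e}\in\cL$ for each monomial form $e$.

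The Bernstein polynomials
\[
B_m(P)=\sum_{j=0}^m\chi(j/m)\binom mjP^j(1-P)^{m-j}
\]
converge to $\chi$ in $C^\infty([0,1])$, see~\cite{Lor}. They have order at least $m/4$, and $\|B_m\|_2\leqslant C9^m$. Put $\tau_m=100^{-m}$ and apply Corollary~\ref{expand} to $\beta=\tau_mB_me$. The error is $O(\tau_m(0.81^m+\kappa^{m/4}))=o(\tau_m)$. We thus obtain exact braid Hamiltonians $H^m_t=\delta\gamma^m_t$ such that $V_{H^m_t}/\tau_m\to V_{\chi\delta e}$ on $N_h$, with all derivatives and uniformly in $t$. Hence
\begin{equation}\label{cut}
V_{\psi H^m_t}/\tau_m\longrightarrow V_{\psi\chi\delta e}\quad\text{in }C^\infty(N).
\end{equation}
Let $\phi_t$ and $\phi_t'$ be the flows of $H^m_t$ and $\psi H_t^m$. Since $\phi_t$ preserves $P$ and the bracket, the isotopy $\phi_t^{-1}\phi'_t$ is generated by
\[
(\psi H^m_t-H^m_t)\circ\phi_t=\delta\big((\psi-1)\phi_t^*\gamma^m_t\big).
\]
By $S(a)$, this isotopy lies in the closure of $PB_3$. As $\phi_1$ is a pure braid, $\phi_1'$ lies in the closure too. Now \eqref{cut} and Lemma~\ref{closure}(1) conclude the proof.
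\end{proof}

\section{Proof of the Main Theorem}\label{Proof}

Fix $\theta\in(0,\theta_0]$. We may assume that $\cM$ is not a point.

\subsection{Choices of generators}
Add to $\Sigma$ one more boundary component, containing the base point. We recover $\cM$ by requiring its holonomy to be trivial. A \emph{marking} is an ordered system of three arcs from the base point to the distinguished components. The arcs are disjoint except at the base point, which they leave in the given order. A marking assigns to a representation a triple $(A_1,A_2,A_3)\in C_\theta^3$, hence a point $z\in\IR^4$. Any two markings differ by a homeomorphism which normalizes $\Gamma$.

Fix a marking. The surface is the boundary connected sum of a disc with three holes, containing the arcs, and a surface $\Sigma'$. Choose a basis $w_1,\dots,w_k$ of $\pi_1(\Sigma')$ made of simple loops, with $w_1$ non-separating if the genus is positive. We work on the compact manifold
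\[
\mathcal R=C_\theta^3\times\SO^k
\]
of representations, and also write $w_i$ for the holonomy of $w_i$.

Orient $w_i$ so that it returns to the base point on the side next to the third arc. Prefixing the third arc with $w_i$ then gives a new marking, the \emph{push} along $w_i$, with triple $(A_1,A_2,w_iA_3w_i^{-1})$. We also use the \emph{second marking}, obtained by applying $\sigma_2$. Its triple is $(A_1,A_2A_3A_2^{-1},A_2)$, and it has its own pushes.

Let $\cL$ now be the space of invariant functions $F$ on $\mathcal R$ with $V_F\in\cL(\Gamma)$. It is a closed Lie algebra. Theorem~\ref{three}, inequality \eqref{size} and facts (2) and (3) of Section~\ref{QP} give
\begin{equation}\label{input}
\{F,G\}\circ z\in\cL\qquad\text{for every marking and all }F,G\in C^\infty(\IR^4).
\end{equation}
Call $\rho\in\mathcal R$ \emph{good} if it has an invariant neighbourhood $U$ such that $\{G,F\}\in\cL$ for all invariant $F,G$ with $G$ supported in $U$. The flows of elements of $\cL$ preserve the set of good points.

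\subsection{Generic representations}
Call $\rho$ \emph{generic} if $A_2,A_3$ do not commute and if the following holds for each of the $2k+2$ markings above: the first two entries of the triple do not commute, and their product does not commute with the third entry.

\begin{lemma}\label{genericgood}
A generic representation is good.
\end{lemma}
\begin{proof}
List the markings as follows: the first, the second, then the pushes. Let $z^1,\dots,z^m$ be their maps to $\IR^4$, and put $u=(z^1,\dots,z^m)$.

If the first two axes of a triple are independent, then they and $z$ determine the third axis smoothly. Thus, near $u(\rho)$, the map $z^1$ determines $v_1,v_2,v_3$ up to rotation, and the pushes determine $w_iv_2$ and $w_iv_3$, hence $w_i$. So the $u$--preimages of small neighbourhoods of $u(\rho)$ are small neighbourhoods of the orbit of $\rho$. Every invariant function supported in such a preimage is a smooth function of $u$.

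For each marking, the flow of its function $Z$ rotates the first two axes about the axis of their product and fixes the third. By genericity, this flow is not tangent to the orbit of $\rho$. So $Z$ has non-zero bracket at $\rho$ with some coordinate of $z^j$. Let $y_j$ denote this function $Z$. For $f_j\in C^\infty(\IR^4)$, the functions $L_j=\{y_j,f_j\circ z^j\}$ lie in $\cL$ by \eqref{input}. The expression
\[
D(f_1\otimes\dots\otimes f_m)=\{L_m,\{\dots,\{L_2,L_1\}\}\}
\]
extends to a differential operator $DF=\sum a_\alpha\cdot(\partial^\alpha F)\circ u$ on $C^\infty(\IR^{4m})$. Sums of tensor products are dense, so $DF\in\cL$ for all $F$. For a linear function $l$ on $\IR^{4m}$, write $l\circ u=l_1+\dots+l_m$, with $l_j$ linear in $z^j$. The symbol of $D$ is
\[
\sigma_l=\prod_{j=1}^m\{y_j,l_j\}\ \prod_{j=2}^m\{l_j,l_1+\dots+l_{j-1}\}.
\]
At $\rho$, each factor is a non-zero polynomial in $l$. This is clear for the first product. For the second, note that a push has the same function $Z$ as the marking it comes from, and that the function $Y$ of the second marking is the function $Z$ of the first. So we can find a basis $l^1,\dots,l^{4m}$ of linear functions with $\sigma_{l^i}(\rho)\neq0$. Put $u_i=l^i\circ u$.

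Apply Lemma~\ref{symbol} to $D$, with $w=l^i$ and $G=1$, and replace each form $A\,dB$ by $\{A,B\}$. This gives $\{\sigma_{l^i}^2\,F\circ u,\,u_i\}\in\cL$ for all $F$. Hence $\{G,u_i\}\in\cL$ for every invariant $G$ supported near the orbit of $\rho$. Finally, any invariant $F$ equals some $f(u_1,\dots,u_{4m})$ near this orbit, and then $\{G,F\}=\sum_i\{G\,\partial_if,u_i\}\in\cL$.
\end{proof}

\subsection{Dense representations}

\begin{lemma}\label{densegood}
Every $\rho\in\mathcal R$ whose class lies in $\cM^\circ$ is good.
\end{lemma}

The proof rests on two claims. Write $B=A_1A_2A_3\in\SU$, and note that $B\neq-1$.

\begin{claim}
For some marking, the triple of $\rho$ is non-commuting and $B\neq1$.
\end{claim}
\begin{proof}[Proof of the claim]
If the triple commutes, some $w_i$ moves the line containing the axes, because $\rho$ has dense image. A push then makes the triple non-commuting.

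Assume now that the triple is non-commuting and $B=1$. Then no two of its entries commute. If some $w_i\neq1$, it moves $v_3$ or $v_2$, so a push of the first or of the second marking has the required properties.

Suppose that all $w_i$ are trivial. The genus is positive, since otherwise $\cM$ is a point. Push along $w_1$; the triple is unchanged. A simple closed curve in $\Sigma'$ crossing $w_1$ once meets the new marking in a single point of its third arc. Slide this curve over the third boundary component. We get a curve disjoint from the new marking, with holonomy conjugate to $A_3^{\pm1}$. So we are back in the previous case.
\end{proof}

Use this marking as the first one. Let $\mathcal F$ be the $3$--manifold of non-commuting triples with product $B$, the $w_i$ being fixed.

\begin{claim}
The generic representations are dense in $\mathcal F$.
\end{claim}
\begin{proof}[Proof of the claim]
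Since $\sigma_2$ is a diffeomorphism of $\mathcal F$, it suffices to treat the first marking and its pushes. The loci where $A_1,A_2$ commute, or where $A_2,A_3$ commute, have dimension at most $2$. Off the first locus, $(A_1,A_2)\mapsto A_1A_2$ is a submersion, hence so is $A_3\colon\mathcal F\to C_\theta$. It remains to see that, for any $w\in\SO$, the analytic condition
\[
wA_3w^{-1}\ \text{commutes with}\ BA_3^{-1}
\]
fails for some $A_3\in C_\theta$. Suppose not, and let $b$ be the axis of $B$. Taking $v_3=-b$ shows that $wb=\pm b$. Next take $v_3\perp b$. Then $wv_3\perp b$, whereas the axis of $BA_3^{-1}$ has a non-zero component along $b$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{densegood}]
By fact (4), the fields $V_{H\circ z}$ span $T_\rho\mathcal F$. Since $B\neq\pm1$, the conjugation orbit meets $T_\rho\mathcal F$ in a line. So the Poisson bracket of $\IR^4$ is non-zero at $z(\rho)$. Integrating in a flow box, we can write any $H$ near $z(\rho)$ as $\{F,G\}$. By \eqref{input}, the fields of elements of $\cL$ which depend only on $z$ therefore span $T_\rho\mathcal F$. Their flows carry $\rho$ to every point of a neighbourhood of $\rho$ in $\mathcal F$. One of these points is generic, hence good by Lemma~\ref{genericgood}. So $\rho$ is good.
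\end{proof}

\subsection{End of the proof}
By approximation with step functions in $t$, we may assume that $H$ is autonomous. Let $\varpi$ be the symplectic form on a component of $\cM^\circ$, of dimension $2n$. Since $\int H\varpi^n=0$, we have $H\varpi^n=d(\alpha\wedge\varpi^{n-1})$ for a compactly supported $1$--form $\alpha$. Writing $\alpha$ as a finite sum of forms $G\,dF$ gives $H=\sum\{G_i,F_i\}$, where the $G_i$ have arbitrarily small compact supports.

Extend $F_i$ and $G_i$ to invariant functions on $\mathcal R$, with $G_i$ supported in a good neighbourhood consisting of dense representations. By Lemma~\ref{densegood}, $\sum\{G_i,F_i\}\in\cL$. Its flow is thus a limit of elements of $\Gamma$ in $\mathrm{Diff}(\mathcal R)$. It induces the flow of $H$ on $\cM^\circ$ and the identity on $\cM\setminus\cM^\circ$. This proves the Main Theorem.\qed

\section{Some applications}\label{Applications}

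\subsection{First consequences}

\begin{corollary}\label{sphere}
Let $n\geqslant4$ and $0<\theta\leqslant\theta_0$, and let
\[
\cM_n(\theta)=\{(A_1,\dots,A_n)\in C_\theta^n\mid A_1\cdots A_n=1\}/\SU .
\]
Suppose that $\cM_n(\theta)$ contains no abelian representation; for instance, $n$ is odd and $n\theta<2\pi$. Then the image of the pure braid group is a $C^\infty$--dense subgroup of the Hamiltonian group of the closed symplectic manifold $\cM_n(\theta)$.
\end{corollary}
\begin{proof}
The pure braid group is generated by conjugates of $\sigma_1^2$, which are Hamiltonian by \eqref{twist}. A non-abelian group generated by elements of $C_\theta$ preserves no line, so it is dense in $\SO$. Thus $\cM_n(\theta)$ is a union of compact components of $\cM^\circ$. Any Hamiltonian on it has zero integrals after subtracting a locally constant function.
\end{proof}

\begin{corollary}
In the setting of the Main Theorem, let $\mathcal Y$ be a component of $\cM^\circ$. For every $k$, the closure of the $\Gamma$--orbit of any $k$--tuple of distinct points of $\mathcal Y$ contains $\mathcal Y^k$.
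\end{corollary}
\begin{proof}
Compactly supported Hamiltonian isotopies act transitively on such tuples. The integral of the Hamiltonian can be corrected away from the trajectories of the points.
\end{proof}

\subsection{Proof of the Realization Theorem}

\subsubsection{Plats and the volume form}
Let $\mathcal X$ be the space of conjugacy classes of non-commuting triples with $0<\theta\leqslant\theta_0$ and $A_1A_2A_3\in C_\theta$. It is the small-angle part of the representation space of the four-punctured sphere. The two halves of a $4$--plat presentation of the unknot define the surfaces
\[
Q_1=\{A_1A_2=1\},\qquad Q_2=\{A_2A_3=1\}
\]
in $\mathcal X$. Inserting $\beta\in PB_3$ between the two halves gives a knot $K_\beta$ with at most two bridges, and $\widehat R_0(K_\beta)=Q_1\cap\beta Q_2$. The regular representations are the transverse intersection points~\cite[Proposition 3.3]{Heu}. By definition~\cite[Section 3.4]{Dub}, there are fixed smooth volume forms $\nu_1,\nu_2,\nu$ on $Q_1,Q_2,\mathcal X$ such that
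\begin{equation}\label{dubois}
\omega^{K_\beta}=(\nu_1\wedge\beta_*\nu_2)/\nu .
\end{equation}

On $\mathcal X$ we have $p=4\sin^2\theta$ and $q=0$, so $z$ embeds $\mathcal X$ in $\{q=0\}$. For fixed $p$ and $0<Y<p$, the equation $q=0$ reads $XYZ=(X+Y+Z-p)^2$. This is an ellipse in the $(X,Z)$--plane, and it is a single orbit of the Hamiltonian flow of $Y$. It meets $Q_1=\{Z=0\}$ and $Q_2=\{X=0\}$ in one point each, and these points are distinct. So $\mathcal X\cap\{0<Y<p\}$ has action-angle coordinates $(\theta,I,\varphi)$, with $I$ a function of $(\theta,Y)$, in which
\[
Q_1=\{\varphi=0\},\qquad Q_2=\{\varphi=f_0(\theta,I)\},\qquad0<f_0<2\pi .
\]

\subsubsection{A Hamiltonian model}
Let $f(\theta,I)$ agree with $f_0$ outside a compact set, and suppose that
\begin{equation}\label{moments}
\int(f-f_0)\,dI=\int I\,(f-f_0)\,dI=0\quad\text{for each }\theta .
\end{equation}
Then $f-f_0=\partial_I^2G$ with $G$ compactly supported. The time-one map of
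\[
\partial_IG=\{G\sin\varphi,\cos\varphi\}-\{G\cos\varphi,\sin\varphi\}
\]
preserves $(\theta,I)$ and sends $Q_2$ to $\{\varphi=f\}$. Extend the four functions in these brackets to $\IR^4$, with $G\sin\varphi$ and $G\cos\varphi$ compactly supported in $\{0<Y<p\}$. We obtain a diffeomorphism $\phi$ of $N$. By Theorem~\ref{three}, it is the limit of a sequence $\beta_j\in PB_3$.

If $|f|<2\pi$ and $0$ is a regular value of $f$, then $Q_1\cap\phi Q_2=\{f=0\}$ is transverse. Formula \eqref{dubois}, with $\phi$ in place of $\beta$, endows it with the form
\begin{equation}\label{GL}
g\cdot(d\theta\wedge dI)/df,
\end{equation}
where $g(\theta,I)$ is nowhere zero and does not depend on $f$.

\begin{claim}
Suppose that $\vartheta$ has a unique minimum point on each circle of $C$, and that it is non-degenerate. Then $f$ can be chosen so that $\{f=0\}$, with the function $\theta$ and the form \eqref{GL}, is isomorphic to $(C,\vartheta,\omega)$.
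\end{claim}
\begin{proof}[Proof of the claim]
On each circle, let $J$ be a small arc of the form $\{\vartheta\leqslant\min\vartheta+\epsilon\}$. Choose a function $y$ which is strictly increasing outside $J$ and strictly decreasing on $J$, with critical points only at the ends of $J$. Then $(\vartheta,y)$ embeds the circle in the plane. Identify $y$ with $Y/p$. After shrinking and translating in the $y$--direction, the circles bound disjoint discs in a thin strip $|y-1/2|<\eta$. Reflecting a circle in the $y$--direction reverses its boundary orientation. So we can arrange that $\omega$ is given by \eqref{GL} for a covector field $df$ along $C$ which is positive on outward vectors.

Choose $f_1$ with this differential along $C$, zero on $C$, negative inside the discs and positive outside. We may take $-1<f_1\leqslant f_0$, with $f_1=f_0$ outside a small neighbourhood of the discs in the strip. The integrals \eqref{moments} for $f_1$ are $O(\eta)$. Cancel them by adding two fixed bump functions of $y$, supported near $1/4$ and $3/4$, with coefficients depending on $\theta$. These coefficients are $O(\eta)$ and are supported in a fixed compact interval. For small $\eta$, the resulting $f$ satisfies $|f|<2\pi$ and has no new zero.
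\end{proof}

\subsubsection{Passing to knots}
Take $f$ as in the claim. Near $C$, transversality shows that $Q_1\cap\beta_jQ_2$ is transverse for large $j$ and converges to $C$ in $C^\infty$. By \eqref{dubois}, the volume forms converge to $\omega$.

We must exclude other intersection points, in particular near the abelian representations and near $\theta=0$. In $N$, consider
\[
\widetilde Q_1=\{v_1=-v_2\},\qquad\widetilde Q_2=\{v_2=-v_3\}.
\]
In every slice $\{\theta\}\times(S^2)^3$, including $\theta=0$, they meet transversally along the set $\Lambda=\{v_1=-v_2=v_3\}$ of abelian triples. We have $Y=p$ on $\Lambda$, so $\phi$ is the identity near $\Lambda$. It is also the identity near $\theta=0$. Pure braids fix $\Lambda$ pointwise. Hence, for large $j$, the intersection $\widetilde Q_1\cap\beta_j\widetilde Q_2$ coincides with $\Lambda$ in a fixed neighbourhood of $\Lambda$. The set $\widetilde Q_1\cap\phi\widetilde Q_2$ consists of $\Lambda$ and the triples lying over $C$. By compactness of $N$, there are no further intersection points for large $j$.

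So the knots $K_j=K_{\beta_j}$ have the required representation spaces. They are non-trivial two-bridge knots. They are not torus knots, because the irreducible representations of a torus knot form open arcs~\cite{Kla}. Hence they are hyperbolic~\cite{Men}. A general $\vartheta$ is a $C^\infty$ limit of functions as in the claim, and a diagonal argument completes the proof.\qed

\subsection{Remarks on the constant $\theta_0$}
Some restriction on $\theta$ is necessary. For $n\geqslant5$ odd, the theorem of Daemi--Scaduto~\cite{DS} implies that the pure braid group acts discretely on $\cM_n(\pi/2)$. We have not computed $\theta_0$, and we do not know at which angle density ceases to hold. The Realization Theorem gives no information on the representations of $K_j$ of angle between $\theta_0$ and $\pi-\theta_0$.

\end{document}
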